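\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defin}{Definition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Err}{\mathcal{E}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\spec}{spec}

\begin{document}

\title{Hall Current in Crossed Electric and Magnetic Fields:\\ Kubo's Formula in a Mobility Gap}
\author{Claude}
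\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider independent electrons in the plane, subject to a constant magnetic field, a random potential, and a homogeneous electric field of strength $F$ switched on at rate $\eta$. For Fermi energies in a mobility gap we prove that the current density obeys Kubo's formula in every joint limit $F,\eta\to0$ with $\eta\ge\exp(-F^{-\kappa})$, for some $\kappa>0$. For slow switching the time-averaged Hall current is linear in $F$ up to a stretched exponentially small error.
\end{abstract}

\section{Introduction}

This paper concerns the current that a weak homogeneous electric field drives through a disordered two-dimensional electron gas in a magnetic field. The one-particle Hamiltonian is
$$
H(t)=H-f(t)\,x_1,\qquad H=H_L+V_\omega,\qquad f(t)=F\varphi(\eta t).
$$
Here $H_L$ is the Landau Hamiltonian, $V_\omega$ is a random potential, and $\varphi$ goes from $0$ to $1$. Before the field is applied, all states below the Fermi energy $E_F$ are occupied.

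On a quantum Hall plateau $E_F$ lies in a mobility gap, an interval in which the eigenvalues of $H$ may be dense but the eigenfunctions are localised. Kubo's formula predicts a transverse current density $\sigma F$ with $2\pi\sigma\in\Z$; see \cite{BES,AG,GKS2}. It is derived by letting $F\to0$ at fixed $\eta$ and then $\eta\to0$, a procedure made rigorous for our model in \cite{BGKS}. In an experiment, however, the field acts for a time much longer than $1/F$, and first order perturbation theory does not apply. The question is whether the formula still holds. Justifying it is one of Simon's fifteen problems \cite{Si}.

The answer is well understood when $E_F$ lies in a \emph{spectral} gap. Adiabatic theory then yields Kubo's formula \cite{ES,BDF,Te}, and the Hall response has no power law corrections \cite{KS,BDFL,MM,WM}. But the plateaus owe their width to localised states at the Fermi energy, which these results exclude.

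For a mobility gap the closest work is that of De Roeck, Elgart and Fraas \cite{DEF}. They treat lattice models driven by a bounded potential, a small voltage step across a line. The switching rate is a prescribed stretched exponential of the inverse voltage. They show that the time average of the current agrees with Kubo's formula, with stretched exponential accuracy. A homogeneous field is an unbounded perturbation, and it brings every localised state into resonance with distant extended ones. To our knowledge the problem has remained open in that case.

We solve it here for the continuum model. Put $\eps=\max\{F,\eta\}$, and let $\mathbf j(t)$ be the current density. Theorem \ref{main} shows that for some $\kappa>0$
\begin{equation}\label{intro}
|\mathbf j(t)-\sigma f(t)\mathbf e_2|\le 2F\eps^\kappa,\qquad
\Big|\int_0^t\big(\mathbf j(s)-\sigma f(s)\mathbf e_2\big)\,ds\Big|\le2\eps^\kappa
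\end{equation}
for all $0\le t\le\exp(\eps^{-\kappa})$. No relation between $F$ and $\eta$ is imposed, and the first bound needs no time average. The second says that the transported charge per unit length stays within $2\eps^\kappa$ of the predicted value, however large that value becomes.

The guiding idea comes from the work of Ferrari and Kova\v r\'{\i}k \cite{FK} on the life-time of a single impurity state in crossed fields. A localised state experiences the field only in its own neighbourhood. One may therefore compare with a reference Hamiltonian in which the field is confined to that neighbourhood. We apply this to all localised states near $E_F$ at once.

In Section \ref{aux} we remove the non-resonant transitions caused by the field. The estimates use complex translations, performed in momentum space so that $V_\omega$ need not be analytic. The construction follows the almost invariant subspaces of \cite{Ne,Te} and the time filters of \cite{HW,BDF}. In Section \ref{dec} we show that the remaining transitions across $E_F$ take place, with rare exceptions, inside small isolated clusters. Isolating resonant levels is also central to \cite{DEF}. Each cluster then gets its own reference Hamiltonian, with a local electric field. It follows that the state differs from the Fermi projection, up to a very small error, by a unitary operator which stays local uniformly in time. Section \ref{result} deduces \eqref{intro} from this. We make no statement about times beyond $\exp(\eps^{-\kappa})$.

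\section{The Model}\label{model}

On $L^2(\R^2)$, with $\x=(x_1,x_2)$, let
$$
H=(-i\partial_1+Bx_2)^2-\partial_2^2+V_\omega,\qquad
V_\omega(\x)=V_0+\sum_{a\in\Z^2}\omega_a\,u(\x-a).
$$
The function $u$ is real, bounded and compactly supported. The $\omega_a$ are real, bounded, independent and identically distributed. The constant $V_0$ is chosen so that $V_\omega\ge0$. We write
$$
R=(H+1)^{-1},\qquad v_m=i[H,x_m],\qquad P=1_{(-\infty,E_F]}(H).
$$
Then $\|v_m\psi\|\le2\|H^{1/2}\psi\|$. Distances in the plane are measured in the maximum norm, and $\chi_a$ is the indicator of the unit square centred at $a\in\Z^2$. The diamagnetic inequality gives $\|\chi_aR\|_{HS}\le C$. The letters $C,c$ stand for positive constants independent of $F,\eta,t$ and $\omega$.

We use the standard calculus of covariant operators \cite[Sec.~3]{BGKS}. A measurable family $A_\omega$ is covariant if magnetic translation by $a\in\Z^2$ has the same effect as shifting $\omega$ by $a$. Let $\mathcal N$ be the algebra of essentially bounded covariant families, with norm $\|\cdot\|$. Put
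$$
\T(A)=\E\tr(\chi_0A\chi_0),\qquad \|A\|_2^2=\E\|A\chi_0\|_{HS}^2 .
$$
The covariant families with $\|A\|_2<\infty$ form a Hilbert space $\mathcal L^2$. It is a bimodule over $\mathcal N$, and for $A,A'\in\mathcal L^2$
$$
\|A^*\|_2=\|A\|_2,\qquad \T(AA')=\T(A'A),\qquad|\T(AA')|\le\|A\|_2\|A'\|_2 .
$$
The translations in momentum space,
$$
A_\kk=e^{i\kk\cdot\x}Ae^{-i\kk\cdot\x},
$$
preserve $\T$ and form a strongly continuous unitary group on $\mathcal L^2$. Its generators are $\nabla_mA=i[x_m,A]$, and $\T((\nabla_mA)A')=-\T(A\nabla_mA')$ on their domains.

Fix a compact interval $I\subset(0,\infty)$ with $E_F$ in its interior, and put $P_I=1_I(H)$. Our two conditions are localisation in $I$ and a Wegner estimate.
\begin{itemize}
\item[$(a)$] $P_I=\sum_{a\in\Z^2}p_a$, where the $p_a$ are measurable, mutually orthogonal projections commuting with $H$. Magnetic translation by $b$ takes $p_a$ to the projection $p_{a+b}$ of the shifted configuration. For some $\zeta\in(0,\frac12]$,
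$$
\E\|\chi_bp_a\|_{HS}^2\le Ce^{-|a-b|^\zeta}.
$$
\item[$(b)$] There are $q\ge1$ and $\gamma\in(0,1]$ such that, for all large squares $\Lambda$ made of unit cells, the Dirichlet restriction $H_\Lambda$ satisfies
$$
\PP\{\dist(E_F,\spec H_\Lambda)\le s\}\le C|\Lambda|^qs^\gamma,\qquad 0<s\le1 .
$$
\end{itemize}

\begin{rem}\rm
Condition $(b)$ holds with $q=\gamma=1$ if $u\ge c\chi_0$ and $\omega_0$ has a bounded density \cite{HLMW}.

Condition $(a)$ holds whenever $I$ lies in the region of complete localisation, that is, where multiscale analysis applies. For strong magnetic fields this region is known to contain part of the spectrum \cite{CH,Wa,GKS1}. There the spectrum is pure point, and by \cite[Thm.~1]{GK}
$$
\E\sup_{\lambda\in I}\mathsf W_a(\lambda)\mathsf W_b(\lambda)\le Ce^{-|a-b|^\zeta},\qquad
\mathsf W_a(\lambda)=\sup_{H\psi=\lambda\psi}\frac{\|\chi_a\psi\|}{\|\langle\x-a\rangle^{-\nu}\psi\|},
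$$
where $\nu>1$ is fixed and $\lambda$ runs over the eigenvalues. Put $m_\lambda(a)=\|\chi_a1_{\{\lambda\}}(H)\|_{HS}$. Since $\|\langle\x-a\rangle^{-\nu}P_I\|_{HS}\le C$, the Schwarz inequality gives $\E\sum_\lambda m_\lambda(a)m_\lambda(b)\le Ce^{-|a-b|^\zeta}$. Let $p_a$ be the sum of those eigenprojections for which $a$ is the lexicographically first maximum point of $m_\lambda$. Then $\|\chi_bp_a\|_{HS}^2\le\sum_\lambda m_\lambda(a)m_\lambda(b)$, which gives $(a)$.
\end{rem}

We write $\chi_{\le L}=\sum_{|a|\le L}\chi_a$, and define $\chi_{>L}$, $p_{\le L}$ and $p_{>L}$ in the same way.

\begin{lem}\label{basic}
Assume $(a)$.
\begin{enumerate}
\item For covariant $A$ one has $\|AP_I\|_2^2=\E\|Ap_0\|_{HS}^2$.
\item If $|\psi|\le1_I$, then $\E\|\chi_b\psi(H)\chi_0\|_{HS}^2\le Ce^{-c|b|^\zeta}$.
\item $P$ and $\nabla_mP$ belong to $\mathcal L^2$.
\end{enumerate}
\end{lem}

\begin{proof}
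By covariance,
$$
\|AP_I\|_2^2=\sum_a\E\|\chi_0Ap_a\|_{HS}^2=\sum_a\E\|\chi_{-a}Ap_0\|_{HS}^2=\E\|Ap_0\|_{HS}^2 .
$$
The operator $\psi(H)$ commutes with every $p_a$, so
$$
\|\chi_b\psi(H)\chi_0\|_{HS}\le\|\chi_b\,p_{\le|b|/2}\|_{HS}+\|p_{>|b|/2}\,\chi_0\|_{HS}.
$$
This gives the second statement. For the third, write $P=\psi_1(R)+\psi(H)$ with $\psi_1\in C_0^\infty(\R)$ and $|\psi|\le1_I$. Both $R$ and $\nabla_mR=Rv_mR$ lie in $\mathcal L^2$, and $\|\nabla_me^{isR}\|_2\le|s|\,\|\nabla_mR\|_2$. Hence $P$ and $\nabla_m\psi_1(R)$ lie in $\mathcal L^2$. So does $\nabla_m\psi(H)$, by the second statement.
\end{proof}

The Kubo conductivity
\begin{equation}\label{kubo}
\sigma=i\,\T\big(P[\nabla_1P,\nabla_2P]\big)
\end{equation}
is therefore well defined. With our signs a full Landau level contributes $-1/2\pi$.

The random variables
\begin{equation}\label{Xi}
\Xi_a=\sum_be^{|a-b|^\zeta/2}\|\chi_bp_a\|_{HS}^2
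\end{equation}
have bounded expectation. So almost surely each $p_a$ has finite rank and $\Xi_a\le C_\omega(1+|a|)^3$. It follows that $\mathcal D=\bigcap_nD(|\x|^n)$ is invariant under every bounded $A=P_IAP_I$ such that $p_aAp_b=0$ for large $|a-b|$. It is also invariant under every $A$ with all $\nabla^\alpha A$ bounded, and hence under $1_\Delta(H)$ for every half-line $\Delta$ with endpoint in $I$. Identities in which $x_1$ occurs outside a commutator are meant on $\mathcal D$.

We now define the dynamics. The real switching function $\varphi$ is fixed and of Gevrey class $2$:
$$
\varphi=0\text{ on }(-\infty,0],\qquad\varphi=1\text{ on }[1,\infty),\qquad|\varphi^{(n)}|\le c_\varphi^{\,n+1}(n!)^2 .
$$
Put $k(t)=\int_0^tf$. The operators $H+k(t)v_1+k(t)^2$ have the common domain $D(H)$. They generate a covariant unitary propagator $U_0(t)$, with $U_0(0)=1$, which preserves this domain \cite[Sec.~2]{BGKS}. The propagator of $H(t)$ is $U(t)=e^{ik(t)x_1}U_0(t)$. The state and the current density are
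$$
\rho(t)=U(t)PU(t)^*,\qquad j_m(t)=\T(v_m\rho(t)).
$$
By the ergodic theorem, $\mathbf j(t)$ is the current per unit area in almost every sample. For a unit vector $\psi\in D(H)$ the energy $e(t)=\langle U\psi,HU\psi\rangle$ satisfies $|\dot e|=|f\langle U\psi,v_1U\psi\rangle|\le2|f|e^{1/2}$. Consequently, for $F\le1$,
\begin{equation}\label{energy}
\|v_m\rho(t)\|+\|v_m\rho(t)\|_2\le C(1+t).
\end{equation}

From now on $(a)$ and $(b)$ are assumed, and $\eps=\max\{F,\eta\}$ is small. We use an energy scale $\delta$ and two length scales $\ell$ and $r$:
\begin{equation}\label{scales}
\delta=\eps^{1/3},\qquad\ell=\lceil\eps^{-\beta}\rceil,\qquad r=\sqrt\ell,\qquad\beta=\frac{\gamma}{6q+120}.
\end{equation}
Thus $\delta\le\delta^\gamma\le C\ell^{-2q-40}$.

\section{Auxiliary Hamiltonian}\label{aux}

We shall transform $H(t)$ into an operator in which the field couples two states of $\Ran P_I$ only if their energies differ by $O(\delta)$.

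Let $D=\big((c_\varphi\eta)^{-1}\partial_t,\ r^{-1}\nabla_1,\ r^{-1}\nabla_2\big)$. For $\mathcal N$-valued functions $A(t)$ such that $A(t)_\kk$ is norm smooth in $(t,\kk)$, we use the Gevrey norms of \cite{MS},
$$
\|A\|_{(\theta)}=\sum_{\alpha\in\mathbb N_0^3}\frac{\theta^{2|\alpha|}}{(\alpha!)^2}\,\sup_t\|D^\alpha A(t)\| .
$$
They are submultiplicative, by Leibniz' rule. Since $(n+1)(\theta-d)^nd\le\theta^{n+1}$, they satisfy
\begin{equation}\label{cauchy}
\|D_jA\|_{(\theta-d)}\le d^{-2}\|A\|_{(\theta)},\qquad0<d<\theta .
\end{equation}
Also $\|f\|_{(1/2)}\le CF$. To include the electric potential, we consider operators
$$
Z=-z\,f(t)x_1+A(t),\qquad z\in\R,\quad A=A^*,
$$
and set $|Z|_\theta=|z|Fr+\|A\|_{(\theta)}$ for $\theta\le\frac12$.

Put $\Gamma_s=e^{isR}P_I$. Choose $\phi\in C_0^\infty((-2,2)^2)$ with $0\le\phi\le1$ and $\phi=1$ on $[-1,1]^2$, and write $\phi(\x)=\int\check\phi(\kk)e^{i\kk\cdot\x}d\kk$. The operator
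$$
\tilde\Gamma_s=\int\check\phi(\kk)\,(\Gamma_s)_{\kk/r}\,d\kk
$$
has the kernel of $\Gamma_s$ multiplied by $\phi((\x-\x')/r)$.

\begin{lem}\label{transl}
For all $s\in\R$,
\begin{gather}
\|R\|_{(1)}+\|\tilde\Gamma_s\|_{(1)}\le C,\qquad\|e^{isR}\|_{(1)}\le Ce^{C|s|^{1/2}},\label{gev}\\
\|\Gamma_s-\tilde\Gamma_s\|_2+\|\nabla_1(\Gamma_s-\tilde\Gamma_s)\|_2\le Ce^{-cr^\zeta}.\label{trunc}
\end{gather}
\end{lem}

\begin{proof}
We have $H_\kk=H-\kk\cdot\mathbf v+\kk\cdot\kk$, and $v_mR$ is bounded. So $R_\kk$ extends holomorphically to a complex polydisc $|\kk|\le k_0$, where $\|R_\kk-R\|\le C|\kk|$. The Dyson series gives $\|e^{isR_\kk}\|\le e^{C|s||\kk|}$. Cauchy's inequality with radius $k_0(1+|s|)^{-1/2}$ yields
$$
\|\nabla^\alpha e^{isR}\|\le\alpha!\,\big(C(1+|s|)^{1/2}\big)^{|\alpha|}e^{C|s|^{1/2}} .
$$
Likewise $\|\nabla^\alpha R\|\le\alpha!\,C^{|\alpha|+1}$. By Bernstein's inequality,
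$$
\|(r^{-1}\nabla)^\alpha\tilde\Gamma_s\|\le\|\partial^\alpha\check\phi\|_{L^1}\le2^{|\alpha|}\|\check\phi\|_{L^1}.
$$
Summing over $\alpha$ proves \eqref{gev}. The kernel of $\Gamma_s-\tilde\Gamma_s$ vanishes for $|\x-\x'|\le r$ and is dominated by that of $\Gamma_s$. So \eqref{trunc} follows from Lemma \ref{basic}.
\end{proof}

Fix a real even function $g$ with $|g(s)|\le Ce^{-|s|^{2/3}}$, such that $\hat g(k)=\int g(s)e^{iks}ds$ is supported in $[-1,1]$ and $\hat g(0)=1$. One may take for $\hat g$ a bump function of Gevrey order less than $3/2$. The function $w(s)=\int_{-\infty}^sg-1_{s>0}$ is odd, and $|w(s)|\le Ce^{-|s|^{2/3}/2}$. For $\mu>0$ define
$$
\mathcal B_\mu Z=\int\mu g(\mu s)\,e^{isR}Ze^{-isR}ds,\qquad
\J_\mu Z=\int w(\mu s)\,e^{isR}Ze^{-isR}ds .
$$
Integration by parts gives $Z-i[R,\J_\mu Z]=\mathcal B_\mu Z$. Moreover,
\begin{equation}\label{band}
\langle\psi,(\mathcal B_\mu Z)\psi'\rangle=0
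\end{equation}
if the spectral supports of $\psi,\psi'\in\mathcal D$ with respect to $R$ are more than $\mu$ apart. For bounded $Z$ this follows from the support of $\hat g$. For $Z=x_1$ it follows by truncating $x_1$, because $\|x_1e^{-isR}\psi'\|$ grows at most linearly in $s$.

Fix $\mu_0>0$ smaller than half the distance from $(1+E_F)^{-1}$ to $\{(1+E)^{-1}:E\ge0,\ E\notin I\}$. We use the narrow filter $\mu=\delta$ inside the mobility gap and the wide filter $\mu=\mu_0$ elsewhere:
\begin{align}
\J Z&=\J_{\mu_0}Z+P_I(\J_\delta Z-\J_{\mu_0}Z)P_I,\nonumber\\
Z-i[R,\J Z]&=\mathcal B_{\mu_0}Z+P_I(\mathcal B_\delta Z-\mathcal B_{\mu_0}Z)P_I .\label{twofilters}
\end{align}
Write $\operatorname{Re}A=\frac12(A+A^*)$. Since $w$ is odd,
\begin{equation}\label{J}
\J Z=\int w(\mu_0s)\,e^{isR}[Z,e^{-isR}]\,ds
+\int\big(w(\delta s)-w(\mu_0s)\big)\operatorname{Re}\big(\Gamma_s[Z,\Gamma_s^*]\big)\,ds .
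\end{equation}
Let $\tilde\J Z$ be the same expression with $\tilde\Gamma_s$ in place of $\Gamma_s$. It is self-adjoint and covariant. By \eqref{cauchy} and \eqref{gev},
\begin{equation}\label{Jbound}
\|\tilde\J Z\|_{(\theta)}\le C\delta^{-1}|Z|_\theta,\qquad\theta\le\tfrac12 .
\end{equation}
Localisation is what makes this useful. The narrow filter involves times of order $1/\delta$, yet by \eqref{trunc} it can be cut off at the much smaller distance $r$.

\begin{prop}\label{normal}
There are a unitary $S(t)\in\mathcal N$ and self-adjoint $Z'(t),X(t)\in\mathcal N$ such that, with $Z=-fx_1+Z'$,
\begin{equation}\label{nf}
S^*\big(H(t)-i\partial_t\big)S=H+Z-i[R,\tilde\J Z]+X-i\partial_t .
\end{equation}
They satisfy
\begin{gather}
\|Z'\|_{(1/4)}\le Fr,\qquad\|X\|\le2^{-\ell}Fr,\label{ZX}\\
\|\dot S\|\le CF\ell^{-2},\qquad\|\nabla_mS\|\le C\ell^{-2},\qquad\|S\|_{(1/4)}+\|H(S-1)\|\le C.\label{S}
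\end{gather}
For $t\le0$ one has $S=1$ and $Z=0$. For $t\ge1/\eta$ all these operators are independent of $t$.
\end{prop}

\begin{proof}
Put $\theta_n=\frac12-\frac n{4\ell}$. For $0\le n\le\ell$ we construct
$$
H_n=H+Z_n-i[R,\tilde\J Z_n]+X_n,\qquad Z_n=\sum_{j<n}X_j,\qquad|X_n|_{\theta_n}\le2^{-n}Fr,
$$
with $X_n$ bounded for $n\ge1$. We start from $X_0=-fx_1$, so that $H_0=H(t)$. Given $H_n$, let
$$
G_n=R(\tilde\J X_n)R,\qquad L_n=i[R,\tilde\J X_n].
$$
Then $HG_n$ is bounded and $i[H,G_n]=-L_n$. Define $H_{n+1}$ by
$$
H_{n+1}-i\partial_t=e^{-iG_n}(H_n-i\partial_t)e^{iG_n}.
$$
It has the required form, with
$$
X_{n+1}=\int_0^1\Big\{e^{-i\tau G_n}\big(i[H_n-H,G_n]+\dot G_n\big)e^{i\tau G_n}
+L_n-e^{-i\tau G_n}L_ne^{i\tau G_n}\Big\}\,d\tau .
$$
By \eqref{Jbound},
$$
|H_n-H|_{\theta_n}\le C\delta^{-1}Fr,\qquad
\|G_n\|_{(\theta_n)}+\|L_n\|_{(\theta_n)}\le C\delta^{-1}|X_n|_{\theta_n}\le1 .
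$$
Applying \eqref{cauchy} with $d=1/(4\ell)$, we obtain
$$
\|X_{n+1}\|_{(\theta_{n+1})}\le C\ell^2\big(\delta^{-1}Fr+\eta\big)\delta^{-1}|X_n|_{\theta_n}
\le C\ell^3\delta\,|X_n|_{\theta_n}\le\tfrac12|X_n|_{\theta_n}.
$$
This completes the induction.

Set $S=e^{iG_0}\cdots e^{iG_{\ell-1}}$, $Z=Z_\ell$ and $X=X_\ell$. Then \eqref{nf} and \eqref{ZX} hold. Summing the bounds on $G_n$ and $HG_n$ gives
$$
\|S-1\|_{(1/4)}+\|H(S-1)\|\le C\delta^{-1}Fr .
$$
In particular $\|\dot S\|\le C\eta\delta^{-1}Fr$ and $\|\nabla_mS\|\le C\delta^{-1}Fr^2$, which implies \eqref{S}. The last two statements hold because the construction is local in $t$.
\end{proof}

With this $Z$, our auxiliary Hamiltonian is
\begin{equation}\label{N}
H+N(t),\qquad N=Z-i[R,\J Z].
\end{equation}

\section{Decoupling of the resonant clusters}\label{dec}

A \emph{level} is a pair $\xi=(a,\lambda)$ for which $p_\xi=p_a1_{\{\lambda\}}(H)$ is not zero. The $p_\xi$ are mutually orthogonal and sum to $P_I$. By \eqref{twofilters},
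\begin{equation}\label{blocks}
p_\xi Np_{\xi'}=\hat g\Big(\frac{(1+\lambda)^{-1}-(1+\lambda')^{-1}}{\delta}\Big)\,p_\xi Zp_{\xi'} .
\end{equation}
This block vanishes unless $|\lambda-\lambda'|\le c_0\delta$, where $c_0=(1+\max I)^2$. We split
$$
P_INP_I=N^{\rm near}+N^{\rm far},
$$
where $N^{\rm near}$ consists of the blocks with $|a-a'|\le\ell$.

Call a site $a$ \emph{regular} if $\Xi_a\le e^{\ell^\zeta/4}$; see \eqref{Xi}. This fails with probability at most $Ce^{-\ell^\zeta/4}$. Since $\|\chi_bP_I\|_{HS}\le C$, a regular site satisfies
\begin{equation}\label{regular}
\sum_{|b-a|>\ell}\|\chi_bp_a\|_{HS}^2\le e^{-\ell^\zeta/4},\qquad
\tr p_a\le C\ell^2,\qquad\|(x_m-a_m)p_a\|\le C\ell .
\end{equation}

\begin{defin}
Two levels are adjacent if $|a-a'|\le\ell$ and $|\lambda-\lambda'|\le c_0\delta$. The connected components of this graph are called clusters. A cluster is active if it contains a level with $|\lambda-E_F|\le c_0\delta$. An active cluster is small if it has at most $\ell^6$ levels and all their sites are regular.
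\end{defin}

The operator $N^{\rm near}$ does not connect different clusters, and a cluster which is not active lies on one side of $E_F$. For a small cluster $\K$ let $Q_\K=\sum_{\xi\in\K}p_\xi$, and let $Q$ be the sum of all these projections. Let $\mathcal A$ be the event that some level $(0,\lambda)$ with $|\lambda-E_F|\le c_0\delta$ belongs to a cluster which is not small.

\begin{lem}\label{clusters}
One has $\|Q\|_2\le C\ell^{-15}$ and $\PP(\mathcal A)\le Ce^{-c\ell^\zeta}$.
\end{lem}

\begin{proof}
Let $\Lambda(a)$ be the square of side $4\ell+1$ centred at $a$. Call $a$ \emph{resonant} if $\dist(E_F,\spec H_{\Lambda(a)})\le\ell^7\delta$. By $(b)$ and \eqref{scales} this has probability at most $C\ell^{2q+7}\delta^\gamma\le\ell^{-32}$. For sites at mutual distances greater than $5\ell$ these events are independent.

Suppose that $(a,\lambda)$ is a level, $a$ is regular, and $|\lambda-E_F|\le c_0\ell^6\delta$. We claim that $a$ is resonant. Take a unit vector $\psi\in\Ran p_{(a,\lambda)}$. Let $J$ be a smooth cut-off with uniformly bounded derivatives, equal to $1$ for $|\x-a|\le\ell+2$ and to $0$ for $|\x-a|\ge\ell+3$. The interior gradient estimate for $H\psi=\lambda\psi$, together with \eqref{regular}, gives
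$$
\|(H_{\Lambda(a)}-\lambda)J\psi\|=\|[H,J]\psi\|\le Ce^{-\ell^\zeta/8}\le\delta\|J\psi\| .
$$
This proves the claim.

All levels of a small cluster satisfy the hypotheses of the claim. So, by Lemma \ref{basic} and \eqref{regular},
$$
\|Q\|_2^2=\E\tr(Qp_0)\le C\ell^2\,\PP\{0\text{ is resonant}\}\le C\ell^{-30}.
$$

Outside an event of probability $C\ell^{14}e^{-\ell^\zeta/4}$, all sites with $|a|\le\ell^7$ are regular. If this is so and $\mathcal A$ occurs, the cluster of $(0,\lambda)$ has more than $\ell^6$ levels. Choose a connected subset of exactly $\ell^6$ levels containing $(0,\lambda)$. Its sites satisfy $|a|\le\ell^7$, and they are resonant by the claim. By \eqref{regular} there are at least $c\ell^4$ of them. Among these we can select $c'\ell^2\ge\ell$ sites at mutual distances greater than $5\ell$. The probability that $\ell$ such resonant sites exist is at most $(9\ell^{14}\cdot\ell^{-32})^\ell\le e^{-\ell}$.
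\end{proof}

We now introduce the reference Hamiltonians. For a small cluster $\K$, let $a^\K$ be its lexicographically first site. On the finite-dimensional space $\Ran Q_\K$ put
\begin{equation}\label{ref}
h_\K(t)=Q_\K\big(H+N^{\rm near}(t)+f(t)\,a^\K_1\big)Q_\K .
\end{equation}
The electric potential enters here only as $-f(t)(x_1-a_1^\K)$, which is small on the cluster wherever the cluster is situated. Define a unitary $Y(t)\in\mathcal N$ by
$$
i\dot Y=h_\K Y\ \text{ on }\Ran Q_\K,\qquad Y=1\ \text{ on }\Ran(1-Q),\qquad Y(0)=1 .
$$
Our approximation to $\rho(t)$ is
\begin{equation}\label{Pi}
\Pi(t)=W(t)PW(t)^*,\qquad W=SY .
\end{equation}
We also write $\Pi_0=YPY^*$, so that $\Pi=S\Pi_0S^*$.

\begin{lem}\label{W}
The function $(t,\kk)\mapsto W(t)_\kk$ is norm smooth, $W(0)=1$, and for all $t$
$$
\|(\nabla_mW)P\|_2\le C\ell^{-2},\qquad\|\dot\Pi\|_2\le CF\ell^{-2},\qquad\|\nabla_m\Pi\|_2+\|H\Pi\|\le C .
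$$
\end{lem}

\begin{proof}
The operator $Y-1$ and its time derivatives connect only regular sites at distance at most $\ell^7$. Their blocks between $\chi_b$ and $\chi_{b'}$ are therefore $O(e^{-c|b-b'|^\zeta})$, with a constant that depends on $\ell$ but not on $\omega$. This gives the smoothness.

Let $\Theta_m=\sum_\K(x_m-a^\K_m)Q_\K$. Then $[x_m,Y]=\Theta_m(Y-1)-(Y-1)\Theta_m^*$. By Lemmas \ref{basic} and \ref{clusters} and by \eqref{regular},
$$
\|\nabla_mY\|_2\le4\|\Theta_m\|_2\le C\ell^7\|Q\|_2\le C\ell^{-8}.
$$
Together with \eqref{S} and $\nabla_mP\in\mathcal L^2$, this gives the bounds on $(\nabla_mW)P$ and $\nabla_m\Pi$.

By \eqref{ZX}, \eqref{blocks} and \eqref{regular}, each block of $\dot h_\K$ has norm at most $C\eta F\ell^7$. Hence $\|\dot h_\K\|\le C\eta F\ell^{13}$, and $\dot h_\K=0$ outside $[0,1/\eta]$. On $\Ran Q_\K$ we have
$$
\frac d{dt}[Y^*h_\K Y,P]=[Y^*\dot h_\K Y,P],\qquad[h_\K(0),P]=0 .
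$$
Integration gives $\|[h_\K,\Pi_0]\|\le CF\ell^{13}$, and so $\|\dot\Pi_0\|_2\le CF\ell^{13}\|Q\|_2\le CF\ell^{-2}$. The bound on $\dot\Pi$ now follows from \eqref{S}. Finally, $\|H\Pi\|\le\|H\Pi_0\|+\|H(S-1)\|\le C$.
\end{proof}

The defect of $\Pi$ in the Liouville equation is
\begin{equation}\label{defect}
\Err(t)=\dot\Pi+i[H,\Pi]-f\,\nabla_1\Pi ,
\end{equation}
where $\Pi H$ means $(H\Pi)^*$. Its terms are estimated one by one in Appendix \ref{app}, with the following outcome.

\begin{lem}\label{error}
For all $t$, $\ \|\Err(t)\|_2\le CF\exp(-c\,\ell^{\zeta/2})$.
\end{lem}

\section{Main result}\label{result}

We first compare $\rho$ with $\Pi$. Let $\Pi_1,\Pi_2\in\mathcal N\cap\mathcal L^2$ be projections, and let $T$ be a covariant symmetric operator with $T\Pi_1,T\Pi_2\in\mathcal N$. Since $(T\Pi_2)^*\Pi_1=\Pi_2T\Pi_1$, cyclicity of $\T$ gives
\begin{equation}\label{diff}
\T(T\Pi_1)-\T(T\Pi_2)=\T\big((T\Pi_1+(T\Pi_2)^*)(\Pi_1-\Pi_2)\big).
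\end{equation}

\begin{prop}\label{state}
For $t\ge0$,
$$
\|\rho(t)-\Pi(t)\|_2+|j_m(t)-\T(v_m\Pi(t))|\le CF(1+t)^2\exp(-c\,\ell^{\zeta/2}).
$$
\end{prop}

\begin{proof}
The function $e^{-ik(t)x_1}\Pi(t)e^{ik(t)x_1}$ is differentiable in $\mathcal L^2$, by Lemmas \ref{basic} and \ref{W}. For fixed $A=A^*\in\mathcal L^2$ with $HA\in\mathcal L^2$, so is $U_0(t)^*AU_0(t)$. The product rule gives
$$
\frac d{dt}\,U^*\Pi U=U^*\Err U .
$$
Since $\Pi(0)=P$, it follows that $\|\rho(t)-\Pi(t)\|_2\le t\sup_s\|\Err(s)\|_2$, and Lemma \ref{error} applies. For the current use \eqref{diff} with $T=v_m$, together with \eqref{energy} and $\|v_m\Pi\|_2\le C$.
\end{proof}

It remains to compute the current of $\Pi$. The algebra is of the kind used for gapped systems in \cite{ST,MM}. For $A,A'\in\mathcal L^2$ let
$$
\Omega_\Pi(A,A')=i\,\T([A,\Pi]A')=-i\,\T(\Pi[A,A']).
$$
This form is antisymmetric and bounded by $2\|A\|_2\|A'\|_2$. By \eqref{kubo}, $\sigma=-\Omega_P(\nabla_1P,\nabla_2P)$. Define the polarisation
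\begin{equation}\label{pol}
\mathcal P_m(t)=-i\,\T\big(PW^*\nabla_mW\big).
\end{equation}

\begin{prop}\label{current}
One has $\dot{\mathcal P}_m=\Omega_\Pi(\dot\Pi,\nabla_m\Pi)$ and
$$
\T(v_m\Pi)=\sigma f\,\delta_{m2}+\dot{\mathcal P}_m-\Omega_\Pi(\Err,\nabla_m\Pi).
$$
\end{prop}

\begin{proof}
For $\kk=k\mathbf e_m$ we have $H\Pi_\kk=\big((H+kv_m+k^2)\Pi\big)_\kk$. Hence $H\Pi_\kk\to H\Pi$ in $\mathcal L^2$ as $k\to0$, and
$$
\T(H\Pi_\kk)-\T(H\Pi)=k\,\T(v_m\Pi)+k^2\T(\Pi).
$$
Apply \eqref{diff} with $T=H$, divide by $k$, and let $k\to0$. Since $\Pi(\nabla_m\Pi)\Pi=0$, we get
$$
\T(v_m\Pi)=\T\big((H\Pi+\Pi H)\nabla_m\Pi\big)=\T\big([[H,\Pi],\Pi]\,\nabla_m\Pi\big).
$$
By \eqref{defect}, $[H,\Pi]=i(\dot\Pi-f\nabla_1\Pi-\Err)$. Therefore
\begin{equation}\label{three}
\T(v_m\Pi)=\Omega_\Pi(\dot\Pi,\nabla_m\Pi)-f\,\Omega_\Pi(\nabla_1\Pi,\nabla_m\Pi)-\Omega_\Pi(\Err,\nabla_m\Pi).
\end{equation}

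Write $\nabla_0=\partial_t$ and $b_j=W^*\nabla_jW$ for $j=0,1,2$. Then
$$
\nabla_j\Pi=W\big(\nabla_jP+[b_j,P]\big)W^*,\qquad\nabla_jb_m-\nabla_mb_j+[b_j,b_m]=0 .
$$
If $A\in\mathcal L^2$ is off-diagonal with respect to $P$, then $\Omega_P([b_j,P],A)=i\T(b_jA)$. Both $\nabla_jP$ and $[b_j,P]$ are off-diagonal, so
$$
\Omega_\Pi(\nabla_j\Pi,\nabla_m\Pi)=\Omega_P(\nabla_jP,\nabla_mP)
+i\,\T\big(b_j\nabla_mP-b_m\nabla_jP+P[b_j,b_m]\big).
$$
For $(j,m)=(1,2)$, integration by parts turns the last trace into
$$
\T\big(P(\nabla_1b_2-\nabla_2b_1+[b_1,b_2])\big)=0 .
$$
Thus $\Omega_\Pi(\nabla_1\Pi,\nabla_2\Pi)=-\sigma$. For $j=0$ we have $\nabla_0P=0$, and so
$$
\Omega_\Pi(\dot\Pi,\nabla_m\Pi)=i\,\T\big(P([b_0,b_m]-\nabla_mb_0)\big)=-i\,\T(P\dot b_m)=\dot{\mathcal P}_m .
$$
Insert both identities into \eqref{three}.
\end{proof}

\begin{thm}\label{main}
Assume $(a)$ and $(b)$. There exist $\kappa,\eps_0>0$ with the following property. If $F,\eta>0$ and $\eps=\max\{F,\eta\}\le\eps_0$, then for $0\le t\le\exp(\eps^{-\kappa})$
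\begin{equation}\label{hall}
\big|\,\mathbf j(t)-\sigma F\varphi(\eta t)\,\mathbf e_2-\dot{\mathcal P}(t)\big|\le F\exp(-\eps^{-\kappa}).
\end{equation}
Here $\sigma$ is the Kubo conductivity \eqref{kubo}, and the polarisation satisfies
$$
\mathcal P(0)=0,\qquad|\mathcal P(t)|\le\eps^\kappa,\qquad|\dot{\mathcal P}(t)|\le F\eps^\kappa .
$$
In particular \eqref{intro} holds.
\end{thm}

\begin{proof}
Take $\kappa=\beta\zeta/3$. By Propositions \ref{state} and \ref{current} and Lemmas \ref{W} and \ref{error}, the left side of \eqref{hall} is at most
$$
CF(1+t)^2\exp(-c\,\eps^{-\beta\zeta/2}).
$$
Since $\kappa<\beta\zeta/2$, this proves \eqref{hall} for small $\eps$. Lemma \ref{W} also gives $\mathcal P(0)=0$ and
$$
|\mathcal P_m|\le\|P\|_2\|(\nabla_mW)P\|_2\le C\ell^{-2},\qquad
|\dot{\mathcal P}_m|\le2\|\dot\Pi\|_2\|\nabla_m\Pi\|_2\le CF\ell^{-2}.
$$
As $\ell^{-2}\le\eps^{2\beta}$ and $\kappa<2\beta$, the bounds on $\mathcal P$ follow. The first inequality in \eqref{intro} is now immediate. The second follows by integrating \eqref{hall}, since $F\le\eps^\kappa$.
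\end{proof}

\begin{rem}\rm
The first component of \eqref{hall} says that the longitudinal current is a polarisation current, up to the same small error. Neither a spectral gap nor any information about the spectrum outside $I$ has been used.
\end{rem}

\begin{cor}
Assume $(a)$ and $(b)$, and put $T_F=\exp(F^{-\kappa})$.
\begin{enumerate}
\item If $F\to0$ and $\eta\to0$ in any way such that $\eta\ge1/T_F$, then the current at the end of the switching satisfies $F^{-1}\mathbf j(1/\eta)\to\sigma\mathbf e_2$.
\item If $F$ is small and $2/T_F\le\eta\le F$, then
$$
\Big|\frac2{FT_F}\int_{T_F/2}^{T_F}\mathbf j(t)\,dt-\sigma\mathbf e_2\Big|\le\exp\big(-\tfrac12F^{-\kappa}\big).
$$
\end{enumerate}
\end{cor}

\begin{proof}
In the first case $1/\eta\le\exp(\eps^{-\kappa})$ for small $\eps$, whether $\eps=\eta$ or $\eps=F$. So \eqref{intro} applies at $t=1/\eta$. In the second case $\eps=F$, and $f=F$ on $[T_F/2,T_F]$. By \eqref{hall} the left side is at most $(1+4F^{\kappa-1})/T_F$.
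\end{proof}

\subsubsection*{Conclusion}

Theorem \ref{main} extends the linearity of the Hall current in a homogeneous field, known for spectral gaps \cite{MM,WM}, to mobility gaps. Compared with \cite{DEF}, it treats an unbounded driving potential and a continuum Hamiltonian, covers all small switching rates down to a stretched exponential, and controls the current at each instant.

We expect that some restriction on the time is necessary. At fixed $F$ a localised electron can tunnel over a distance of order $1/F$ to an extended state of the same total energy, much as the impurity states of \cite{FK} are expected to decay. This suggests that the Hall law persists up to times of order $\exp(c/F)$. Our exponent $\kappa$ is far smaller than $1$, and the optimal time scale remains open.

\appendix
\section{Estimate of $\|\Err(t)\|_2$}\label{app}

We call a quantity \emph{negligible} if it is bounded by $CF\exp(-c\ell^{\zeta/2})$, uniformly in $t$. Multiplication by a fixed power of $1/\eps$ preserves this property. By \eqref{nf} and \eqref{N},
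$$
S^*\Err S=\Err_1+\Err_2+\Err_3,
$$
where
$$
\Err_1=i[X,\Pi_0],\qquad
\Err_2=\big[[R,\tilde\J Z-\J Z],\Pi_0\big],\qquad
\Err_3=\dot\Pi_0+i[H+N,\Pi_0].
$$

\subsubsection*{Norms of $\Err_1$ and $\Err_2$}

By \eqref{ZX}, $\|\Err_1\|_2\le2\|X\|\,\|P\|_2$ is negligible. For $\Err_2$ we use \eqref{J} and the identity
$$
\Gamma_s[Z,\Gamma_s^*]-\tilde\Gamma_s[Z,\tilde\Gamma_s^*]
=\Gamma_s[Z,(\Gamma_s-\tilde\Gamma_s)^*]+(\Gamma_s-\tilde\Gamma_s)[Z,\tilde\Gamma_s^*].
$$
Here $\|\Gamma_s\|\le1$, $\|Z'\|\le Fr$ and $\|[Z,\tilde\Gamma_s^*]\|\le CFr$. Hence \eqref{trunc} gives
$$
\|\Err_2\|_2\le C\delta^{-1}Fr\,e^{-cr^\zeta},
$$
which is negligible because $r=\sqrt\ell$.

\subsubsection*{Reduction of $\Err_3$ to the mobility gap}

Let $P_<$ and $P_>$ be the spectral projections of $H$ below and above $I$. All levels of small clusters lie within $\ell^7\delta$ of $E_F$. So $\Ran\Pi_0$ contains only energies at most $E_F+\ell^7\delta$, and $\Ran(1-\Pi_0)$ only energies at least $E_F-\ell^7\delta$. By \eqref{band}, \eqref{twofilters} and the choice of $\mu_0$,
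\begin{align*}
P_<[N,\Pi_0]&=-P_<(\mathcal B_{\mu_0}Z)(1-\Pi_0)=0,\\
P_>[N,\Pi_0]&=P_>(\mathcal B_{\mu_0}Z)\Pi_0=0 .
\end{align*}
These identities and their adjoints show that $[N,\Pi_0]=[P_INP_I,\Pi_0]$. Therefore
$$
\Err_3=i[N^{\rm far},\Pi_0]+\Err_4,\qquad\Err_4=\dot\Pi_0+i[H+N^{\rm near},\Pi_0].
$$
Both terms are covariant, because adding a constant to $x_1$ changes neither.

\subsubsection*{Norm of $N^{\rm far}$}

By Lemma \ref{basic} and \eqref{blocks},
$$
\|N^{\rm far}\|_2^2\le C\,\E\|p_{>\ell}Zp_0\|_{HS}^2 .
$$
The two parts of $Z=-fx_1+Z'$ satisfy
\begin{align*}
\|p_{>\ell}\,x_1p_0\|_{HS}&\le\|\chi_{>\ell/2}\,x_1p_0\|_{HS}+\ell\,\|p_{>\ell}\,\chi_{\le\ell/2}\|_{HS},\\
\|p_{>\ell}Z'p_0\|_{HS}&\le\|Z'\|\big(\|\chi_{>\ell/3}\,p_0\|_{HS}+\|p_{>\ell}\,\chi_{\le2\ell/3}\|_{HS}\big)\\
&\quad+\|\chi_{>2\ell/3}Z'\chi_{\le\ell/3}\|\,\|p_0\|_{HS}.
\end{align*}
By $(a)$, $\E\|p_0\|_{HS}^2\le C$, and the other four Hilbert--Schmidt norms on the right have mean square at most $Ce^{-c\ell^\zeta}$.

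It remains to bound the operator norm in the last line. On operators of the form $\chi_bA\chi_{b'}$, the map $A\mapsto[x_m,A]$ differs from multiplication by $b_m-b'_m$ by a map of norm at most $1$. Choose $m$ with $|b_m-b'_m|=|b-b'|$. For $|b-b'|\ge2$ and every $n$, \eqref{ZX} then gives
$$
\|\chi_bZ'\chi_{b'}\|\le\frac{\|\nabla_m^nZ'\|}{(|b-b'|-1)^n}\le Fr\,\frac{(16r)^n(n!)^2}{(|b-b'|-1)^n}.
$$
Optimising in $n$ yields $\|\chi_bZ'\chi_{b'}\|\le CFr\exp\big(-c\sqrt{|b-b'|/r}\,\big)$. Summation over $b$ and $b'$ gives
$$
\|\chi_{>2\ell/3}Z'\chi_{\le\ell/3}\|\le CFe^{-c\ell^{1/4}} .
$$
Since $\zeta\le\frac12$, the norm $\|N^{\rm far}\|_2$ is negligible.

\subsubsection*{Norm of $\Err_4$}

The operator $\Err_4$ acts in $\Ran P_I$ and does not connect different clusters. On a small cluster it vanishes, by \eqref{ref} and the definition of $Y$. On every other cluster $\Pi_0=P$, so that $\Err_4=i[N^{\rm near},P]$ there.

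A non-zero block of this commutator joins two adjacent levels on opposite sides of $E_F$. Both levels then lie within $c_0\delta$ of $E_F$. Hence $\Err_4p_0=0$ outside the event $\mathcal A$, and by Lemma \ref{basic} and \eqref{blocks}
$$
\|\Err_4\|_2^2\le C\,\E\big(1_{\mathcal A}\|Zp_0\|_{HS}^2\big)
\le CF^2r^2\Big(\ell^4\,\PP(\mathcal A)+\E\|\chi_{>\ell}\langle\x\rangle p_0\|_{HS}^2\Big).
$$
By Lemma \ref{clusters} and $(a)$, $\|\Err_4\|_2$ is negligible. This proves Lemma \ref{error}.

\end{document}
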